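\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{conj}{Conjecture}[section]
\newtheorem{theo}[conj]{Theorem}
\newtheorem{rem}[conj]{Remark}
\newtheorem{defin}[conj]{Definition}
\newtheorem{prop}[conj]{Proposition}
\newtheorem{cor}[conj]{Corollary}
\newtheorem{lema}[conj]{Lemma}
\newtheorem{exam}[conj]{Example}
\newenvironment{pf}{\par\medskip\noindent{\bf Proof:} }{\hfill$\square$\par\medskip}

\begin{document}
\title{\Large Chessboard complexes\\ and the Aharoni--Berger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that each of two matroids on the same ground set can be
covered by $k$ independent sets. Aharoni and Berger conjectured that
$k+1$ common independent sets then cover the ground set. When one
of the matroids is a partition matroid, the partial colorings form a
join of multiple chessboard complexes. In this case we prove the
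conjecture whenever $k$ or $k+1$ is a prime
(Corollary~\ref{cor:between}), and the bound $k+10$ for every $k$
(Theorem~\ref{thm:ten}). In particular, the $n$ bases in Rota's basis
conjecture can always be covered by $n+10$ transversal bases. For two
arbitrary matroids we settle the asymptotic form of the conjecture,
with the bound $k+O(k^{3/4})$ (Theorem~\ref{thm:two}).
\end{abstract}

\section{An overview and motivation}

For a simplicial complex $\mathcal C$ on a finite set $E$ let
$\chi(\mathcal C)$ be the least number of faces which cover $E$. We
identify a matroid with its complex of independent sets. If $M$ is a
loopless matroid with rank function $r$, a theorem of Edmonds
\cite{Ed} says that
\begin{equation}\label{eqn:edmonds}
\chi(M)\le k \quad\Longleftrightarrow\quad
|X|\le k\,r(X)\ \mbox{ for all } X\subseteq E .
\end{equation}
No such formula is available for the complex $M\cap N$ of common
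independent sets of two matroids. The following is expected, see
\cite{AB, ABZ}.

\begin{conj}[Aharoni and Berger]\label{conj:AB}
If $\chi(M)\le k$ and $\chi(N)\le k$, then $\chi(M\cap N)\le k+1$.
\end{conj}

In the paper \cite{JVZ} of Joji\'c, Vre\'cica
and \v Zivaljevi\'c, tuples of disjoint sets which obey a quota
in each block of a partition are organized into a join of {\em
multiple chessboard complexes}, and a theorem of Borsuk--Ulam type for
this join yields a theorem of Tverberg type. Our argument has a similar
outline, with the flats of a matroid in place of convex hulls.

\medskip
The central result is Theorem~\ref{thm:main}. For a prime $p$, an
arbitrary matroid $M$ and a partition matroid $P$, it gives the
implication
\begin{equation}\label{eqn:main}
\bigl(\chi(M)\le p \ \mbox{ and } \ \chi(P)\le p-1\bigr)
\ \Rightarrow\ \chi(M\cap P)\le p .
\end{equation}
Conjecture~\ref{conj:AB} for the pair $(M,P)$ follows whenever $k$ or
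$k+1$ is a prime. For other values of $k$ we divide the ground set
into three parts to which (\ref{eqn:main}) applies, and obtain
$\chi(M\cap P)\le k+10$. The rounding method used for this division is
developed further in Section~\ref{sec:two}. There it gives
$\chi(M\cap N)\le k+O(k^{3/4})$ for all pairs of matroids, with no
restriction on the size of $E$. That section uses no topology.

\medskip
We do not prove Conjecture~\ref{conj:AB} in full. Its exact form
remains open for two general matroids, and also for a matroid and a
partition matroid when neither $k$ nor $k+1$ is a prime.

\medskip\noindent{\small
{\bf Caveat:} In Tverberg theory the prescribed classes are usually
called colors. Here they are called {\em blocks}, and the {\em colors}
label the sets that we construct. Matroids whose number $\chi$ is
mentioned are loopless, but their minors may have loops.}

\subsection{Earlier results}

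Aharoni and Berger \cite{AB} proved by a topological argument that
$\chi(M\cap N)\le 2k$. Together with Ziv \cite{ABZ} they verified the
conjecture for $k=2$. The best general bound known to us is the
following refinement, which still gives $2k$ if $\chi(M)=\chi(N)=k$.

\begin{theo}{\rm (\cite{BG})}\label{thm:BG}
$\chi(M\cap N)\le \chi(M)+\chi(N)$.
\end{theo}

The factor $2$ has been removed when $k$ is large compared with the
logarithm of the size of the ground set. The main example comes from
Rota's basis conjecture \cite{HR}, where $|E|=k^2$, the matroid $M$
has rank $k$, and $N$ is a partition matroid whose blocks are bases of
$M$. In this setting Montgomery and Sauermann \cite{MS} obtained the
bound $(1+o(1))k$. Arndt, Moseley, Pruhs, Swamy and Zlatin
\cite{AMPSZ} obtained $(1+\varepsilon)k$ for two arbitrary matroids,
provided that $k$ is large in terms of $\varepsilon$ and $\log|E|$.

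\medskip
At the other extreme, H\"orsch, Kaiser and Kriesell \cite{HKK}
considered blocks of size two. They covered a union of $k\ge 3$
disjoint bases by a linear number of bases, none of which contains a
whole block. Corollary~\ref{cor:pairs} shows that $k$ such bases are
enough.

\subsection{Chessboard complexes and matroid colorings}

Let $E=B_1\sqcup\ldots\sqcup B_l$, where $|B_j|=t_j$, and let
$c_1,\ldots,c_l$ be positive integers. The associated {\em partition
matroid} $P$ consists of the sets $A$ such that $|A\cap B_j|\le c_j$
for all $j$. Clearly $\chi(P)=\max_j\lceil t_j/c_j\rceil$.

\medskip
The $p$-tuples $(A_i)_{i\in\mathbb Z_p}$ of disjoint faces of $P$ are
the simplices of the deleted join $P^{\ast p}_\Delta$. We record such
a tuple by placing a rook in row $i$ and column $e$ whenever
$e\in A_i$. As in \cite[Section~1.4]{JVZ}, this gives
\begin{equation}\label{eqn:join}
P^{\ast p}_\Delta\cong
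\Delta^{c_1,1}_{t_1,p}\ast\ldots\ast\Delta^{c_l,1}_{t_l,p}.
\end{equation}
Here the multiple chessboard complex $\Delta^{c,1}_{t,p}$ consists of
the placements on a board with $t$ columns and $p$ rows which have at
most $c$ rooks in each row and at most one in each column. We write
$\Delta_{t,p}=\Delta^{1,1}_{t,p}$. The group $\mathbb Z_p$ acts freely
on (\ref{eqn:join}) by shifting the rows. Our task is to find a
simplex which occupies every column and whose rows are independent in
$M$.

\section{Narrow multiple chessboard complexes}

The connectivity and shellability theorems of \cite{JVZ} are strongest
for wide boards, where many columns stay empty. Since we must occupy
all columns, our boards are narrow. In place of connectivity we use
the theorem of Blagojevi\'c, Matschke and Ziegler \cite{BMZ} on joins
of the complexes $\Delta_{p-1,p}$. The next proposition is a form of
their theorem. We include the proof by mapping degrees, which follows
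\cite{VZ}.

\begin{prop}\label{prop:BU}
Let $p$ be an odd prime, let $t_j=c_j(p-1)$ for all $j$, and put
$n=t_1+\ldots+t_l$. There is no $\mathbb Z_p$-equivariant map from the
complex {\rm (\ref{eqn:join})} to a free $\mathbb Z_p$-complex $Y$ of
dimension at most $n-2$.
\end{prop}

\begin{pf}
Cut the $j$-th board into $c_j$ boards with $p-1$ columns each. We see
that (\ref{eqn:join}) contains the invariant subcomplex
$K=(\Delta_{p-1,p})^{\ast s}$, where $s=\sum c_j$ and $n=s(p-1)$.
Let $\partial\sigma$ be the boundary of the simplex with vertex set
$\mathbb Z_p$. Sending every rook to its row defines an equivariant
simplicial map
\[
\theta: K\longrightarrow S=(\partial\sigma)^{\ast s}\cong S^{n-1}.
\]
Each facet of $K$ is mapped isomorphically onto a facet of $S$, and
each facet of $S$ has $((p-1)!)^s$ preimages. Every face of
codimension one in $K$ lies in exactly two facets, and these have
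different images. Hence the facets of $K$, with orientations pulled
back from $S$, add up to a cycle $z$, and
\[
\theta_\ast[z]=((p-1)!)^s\,[S].
\]
Since $p$ is odd, $\mathbb Z_p$ preserves the orientation of $S$. So
$z$ is invariant and, the action being free,
$z=\sum_{g\in\mathbb Z_p}gz_0$ for some chain $z_0$.

Let $h:K\to S$ be another equivariant map. The complex $K$ is free and
$S$ is $(n-2)$-connected, so after an equivariant homotopy $h$ agrees
with $\theta$ on the $(n-2)$-skeleton. The difference cochain $\delta$
of the two maps is invariant. Therefore
$h_\ast[z]-\theta_\ast[z]=\delta(z)[S]=p\,\delta(z_0)[S]$. As $p$ does
not divide $(p-1)!$, we conclude that $h_\ast[z]\ne 0$.

The connectivity of $S$ also provides an equivariant map $Y\to S$.
Composing it with an equivariant map $K\to Y$ we would obtain a map
$h$ with $h_\ast[z]=0$, because $H_{n-1}(Y)=0$.
\end{pf}

\section{Colorings with a prime number of colors}

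We pass from a matroid to an equivariant map by giving each simplex a
level and a sign. This is the usual pattern of proofs based on the
$\mathbb Z_p$-Tucker lemma \cite{Zi}. Related $\mathbb Z_2$-arguments
involving ranks and spans appear in the work of Alishahi and Meunier
\cite{AM} on representations of graphs.

\begin{theo}\label{thm:main}
Let $p$ be a prime. Let $M$ be a matroid and $P$ a partition matroid
on $E$, with $\chi(M)\le p$ and $\chi(P)\le p-1$. Then
$\chi(M\cap P)\le p$.
\end{theo}

\begin{pf}
If $p=2$, every set is independent in $P$ and there is nothing to
prove. Let $p$ be odd. By adding to the blocks new elements, which are
coloops of $M$, we arrange that $t_j=c_j(p-1)$ for all $j$. The
hypotheses still hold. Put $n=|E|$ and assume that
$\chi(M\cap P)>p$.

\medskip
The {\em level} of a nonempty simplex $A=(A_i)_{i\in\mathbb Z_p}$ of
$P^{\ast p}_\Delta$ is
\[
\lambda(A)=\sum_{i} r(A_i).
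\]
Write $|A|=\sum_i|A_i|$. Then $1\le\lambda(A)\le|A|\le n$. If
$\lambda(A)=n$, the sets $A_i$ cover $E$ and are independent in $M$,
contrary to our assumption. So $\lambda$ takes values in
$\{1,\ldots,n-1\}$.

\medskip
Let $\Phi(A)=({\rm cl}\,A_i)_{i\in\mathbb Z_p}$ be the tuple of flats
of $M$ spanned by the rows. Call $A$ {\em diagonal} if all these flats
are equal to the same flat $F$. In that case the $A_i$ are disjoint
subsets of $F$, and (\ref{eqn:edmonds}) gives
$|A|\le|F|\le p\,r(F)=\lambda(A)$. Thus
\begin{equation}\label{eqn:diagonal}
\lambda(A)=|A| \quad\mbox{for every diagonal simplex } A.
\end{equation}

Since $p$ is a prime, $\mathbb Z_p$ acts freely on the set of
nonconstant tuples of flats. It also acts freely on the set of
diagonal simplices. By choosing a representative of every orbit we
obtain equivariant maps $\varepsilon_1$ and $\varepsilon_2$ from these
two sets to $\mathbb Z_p$. Define the {\em sign} of $A$ by
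$\varepsilon(A)=\varepsilon_2(A)$ if $A$ is diagonal, and by
$\varepsilon(A)=\varepsilon_1(\Phi(A))$ otherwise.

\medskip
Suppose that $A$ is a proper face of $A'$ and that
$\lambda(A)=\lambda(A')$. Then $A_i\subseteq A_i'$ and
$r(A_i)=r(A_i')$ for all $i$, so $\Phi(A)=\Phi(A')$. This tuple is not
constant, for otherwise (\ref{eqn:diagonal}) would give $|A|=|A'|$.
Hence $\varepsilon(A)=\varepsilon(A')$.

It follows that in a chain of simplices each level occurs with at most
one sign. In other words, $A\mapsto(\lambda(A),\varepsilon(A))$ is an
equivariant simplicial map from the barycentric subdivision of
$P^{\ast p}_\Delta$ to the join of $n-1$ copies of $\mathbb Z_p$. This
join is a free complex of dimension $n-2$, in contradiction with
Proposition~\ref{prop:BU}.
\end{pf}

\begin{exam}{\rm
The hypothesis $\chi(P)\le p-1$ cannot in general be relaxed to
$\chi(P)\le p$. The standard example is the graphic matroid of $K_4$,
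with the three perfect matchings as blocks and all $c_j=1$. Here
$\chi(M)=\chi(P)=2$. Every common base is a star, and its complement
is a triangle. So $\chi(M\cap P)=3$.}
\end{exam}

\begin{cor}\label{cor:between}
Let $M$ be a matroid and $P$ a partition matroid, with $\chi(M)\le a$
and $\chi(P)\le b$.
\begin{enumerate}
\item[{\rm (i)}] If $b<p\le a$ for some prime $p$, then
$\chi(M\cap P)\le a$.
\item[{\rm (ii)}] If $a\le p\le b+1$ for some prime $p$, then
$\chi(M\cap P)\le b+1$.
\end{enumerate}
In particular Conjecture~\ref{conj:AB} holds for $(M,P)$ whenever $k$
or $k+1$ is a prime.
\end{cor}

\begin{pf}
(i) Partition $E$ into $a$ independent sets of $M$. If one of them is
not in $P$, take its union with $p-1$ of the others and repartition
this union by Theorem~\ref{thm:main}. The number of classes not in $P$
decreases, and we repeat.

(ii) After cutting each block $B_j$ into at most $c_j$ blocks of size
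at most $b$, we may assume that all $c_j=1$. We use induction on $b$,
the case $b=p-1$ being Theorem~\ref{thm:main}. Let $b\ge p$. By
(\ref{eqn:edmonds}) the union of any $u$ blocks of size exactly $b$
has rank at least $ub/a\ge u$. By Rado's theorem \cite{Ra} these
blocks have a transversal which is independent in $M$. We use it as
one color class and apply the induction hypothesis to the rest of $E$.

The last assertion is (ii) with $a=b=k$.
\end{pf}

\section{Colorings with an arbitrary number of colors}

We now round fractional partitions of $E$ at the cost of a bounded
increase of $\chi$. The argument combines the method of Beck and Fiala
\cite{BF} with the splitting of a matroid along tight sets, as used by
Linhares, Olver, Swamy and Zenklusen \cite{LOSZ}.

\begin{defin}
A function $y:E\to\mathbb R_{\ge0}$ is {\em $\kappa$-sparse} in a
matroid with rank function $r$ if
$y(S):=\sum_{e\in S}y(e)\le\kappa\,r(S)$ for all $S$. The set $S$ is
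{\em tight} if equality holds. A {\em decomposition} of the matroid is
a partition of $E$ into {\em pieces} $Q$, each carrying a matroid with
rank function $r_Q$, such that
\begin{equation}\label{eqn:decomp}
\sum_Q r_Q(X\cap Q)\le r(X)\quad\mbox{for all } X\subseteq E.
\end{equation}
\end{defin}

By (\ref{eqn:decomp}), a function which is $\kappa$-sparse on every
piece is $\kappa$-sparse in the original matroid. Likewise, a set
which is independent in every piece is independent.

\medskip
Suppose that $y$ is $\kappa$-sparse on a piece $Q$ and that $S$ is a
nonempty proper tight subset of $Q$. To {\em split} $Q$ is to replace
its matroid by the restriction to $S$ and the contraction of $S$. By
submodularity, (\ref{eqn:decomp}) is preserved. The function $y$ is
$\kappa$-sparse on both new pieces, since for
$T\subseteq Q\setminus S$,
\[
y(T)=y(S\cup T)-y(S)\le\kappa\,\bigl(r_Q(S\cup T)-r_Q(S)\bigr).
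\]
If $Q$ cannot be split, then $y$ remains $\kappa$-sparse on $Q$ after
any sufficiently small change which preserves $y(Q)$. If moreover $Q$
is not tight, any sufficiently small change is allowed. Every
decomposition below starts with the single piece $E$.

\begin{lema}\label{lema:round}
Let $M_1,\ldots,M_h$ be matroids on $E$, and let $\kappa_a\ge0$ and
$D_a\ge2$ be integers $(1\le a\le h)$. Suppose that a finite set of
{\em options} is partitioned into {\em decisions}, and that each
option $o$ carries sets $W_{o,1},\ldots,W_{o,h}\subseteq E$ with
\begin{equation}\label{eqn:half}
\sum_{a=1}^h\frac{|W_{o,a}|}{D_a}<\frac12 .
\end{equation}
For a function $\pi$ which is a probability distribution on each
decision, put $y_a=\sum_o\pi(o)\mathbf 1_{W_{o,a}}$. If for some $\pi$
each $y_a$ is $\kappa_a$-sparse in $M_a$, then there is a
$\{0,1\}$-valued $\pi$ for which each $y_a$ is
$(\kappa_a+D_a-2)$-sparse in $M_a$.
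\end{lema}

\begin{pf}
Call $o$ {\em fractional} if $0<\pi(o)<1$. We change $\pi$ only on
fractional options, and we maintain a decomposition of each $M_a$. The
{\em exposure} of a piece $Q$ of $M_a$ is the sum of $|W_{o,a}\cap Q|$
over all fractional $o$. As soon as its exposure is at most $D_a-1$,
the piece is {\em released}, and it is ignored from then on. The other
pieces are {\em guarded}. We keep $y_a$ $\kappa_a$-sparse on the
guarded pieces and split them whenever possible.

Suppose that there are $f>0$ fractional options. By (\ref{eqn:half})
there are fewer than $f/2$ guarded pieces in all. At most $f/2$
decisions contain a fractional option. Hence there is a nonzero
direction, supported on the fractional options, which preserves the
sum of $\pi$ over each decision and the value $y_a(Q)$ for each
guarded piece $Q$ of each $M_a$. We move in this direction until an
option ceases to be fractional or a guarded piece can be split. Both
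events happen only finitely often, so we end with a $\{0,1\}$-valued
$\pi$. By then all pieces are released.

Let $Q$ be a piece of $M_a$ and $S\subseteq Q$. At the moment of
release we had $y_a(S)\le\kappa_a r_Q(S)$. If $r_Q(S)=0$, then
$W_{o,a}$ misses $S$ for every option of positive probability, and
$y_a(S)$ stays zero. Otherwise $y_a(S)$ increases by strictly less
than $D_a-1$, because each fractional $\pi(o)$ increases by less than
$1$. The final value is an integer, so it is at most
$\kappa_ar_Q(S)+D_a-2\le(\kappa_a+D_a-2)\,r_Q(S)$. The lemma follows
from (\ref{eqn:decomp}).
\end{pf}

The next proof uses the ternary Goldbach theorem: every odd integer
greater than $5$ is a sum of three primes. This is due to Vinogradov
for large integers and to Helfgott \cite{He} in general.

\begin{theo}\label{thm:ten}
Let $M$ be a matroid and $P$ a partition matroid on $E$, with
$\chi(M)\le k$ and $\chi(P)\le k$. Then $\chi(M\cap P)\le k+10$.
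\end{theo}

\begin{pf}
We may assume $k\ge1$. Let $q$ be the odd one of the numbers $k+9$ and
$k+10$, and write $q=p_1+p_2+p_3$ with all $p_i$ prime. If one of the
primes is $2$, then $q-4$ is a prime larger than $k$ and
Theorem~\ref{thm:main} applies directly. Otherwise the numbers
$k_i=p_i-3$ are nonnegative and their sum is $q-9\ge k$.

We apply Lemma~\ref{lema:round} to three copies of $M$, with $D=5$,
and three copies of $P$, with $D=4$. For the $i$-th copy of either
matroid we put $\kappa=k_i$. Each $e\in E$ is a decision with options
$(e,1),(e,2),(e,3)$. The option $(e,i)$ carries $\{e\}$ in the $i$-th
copies of $M$ and $P$, and the empty set in the other copies.
Condition (\ref{eqn:half}) holds because $1/5+1/4<1/2$. The choice
$\pi(e,i)=k_i/(q-9)$ has the required sparsity by
(\ref{eqn:edmonds}). We obtain a partition $E=E_1\sqcup E_2\sqcup E_3$
such that
\[
\chi(M|E_i)\le k_i+3=p_i,\qquad \chi(P|E_i)\le k_i+2=p_i-1.
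\]
By Theorem~\ref{thm:main}, $E_i$ is a union of $p_i$ common
independent sets. Hence $\chi(M\cap P)\le q$.
\end{pf}

\section{Two arbitrary matroids}\label{sec:two}

For a general second matroid we have no substitute for
Proposition~\ref{prop:BU}. The rounding method, however, is enough for
the asymptotic form of Conjecture~\ref{conj:AB}.

\begin{theo}\label{thm:two}
There is an absolute constant $C$ such that
$\chi(M\cap N)\le k+Ck^{3/4}$ for all matroids $M$ and $N$ with
$\chi(M)\le k$ and $\chi(N)\le k$.
\end{theo}

We will remove many common independent sets at once, in such a way
that $\chi$ decreases by nearly their number in both matroids. When a
fractional common independent set is rounded, long alternating paths
can leave too few free parameters. Cutting such paths into short ones
is a familiar device, see for instance \cite{CVZ}. Here we first make
the two ends of a path independent of each other, and we choose the
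position of the cut only at the very end.

\begin{lema}\label{lema:window}
Let $M,N,M',N'$ be matroids on $E$ with $\chi(M),\chi(N)\le k$, and
let $L\ge2$ be even. Suppose that $x:E\to[0,1]$ is $1$-sparse in $M'$
and $N'$, and that $1-x$ is $\kappa$-sparse in $M$ and $N$. Then there
is a set $I\in M'\cap N'$ such that
\[
\chi(M\setminus I),\ \chi(N\setminus I)\ \le\ \kappa+14L+2k/L .
\]
\end{lema}

\begin{pf}
We change $x$ gradually and maintain decompositions of all four
matroids. Initially each $x(e)$ is a {\em variable}. Only fractional
variables, those in the open interval $(0,1)$, are changed. A piece of
$M'$ or $N'$ is guarded until it is {\em discarded}, and a piece of
$M$ or $N$ is guarded until it is {\em released}. We keep $x$
$1$-sparse on the guarded pieces of $M'$ and $N'$, and $1-x$
$\kappa$-sparse on the guarded pieces of $M$ and $N$. Guarded pieces
are split whenever possible.

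\medskip
{\bf (i) Windows.} Suppose that no splitting is possible. Consider a
tight guarded piece $Q$ of $M'$ or $N'$. If $|Q|=1$, its element has
value $0$ or $1$. If $|Q|\ge2$, all its elements are fractional.
Indeed, $x(e)=1$ would make $\{e\}$ tight, and $x(e)=0$ would make
$Q\setminus\{e\}$ tight. A tight guarded piece of size at least two is
called a {\em node}. A node of size two has rank one, it has no loops,
and its two values add up to $1$.

Suppose that $e_0,\ldots,e_L$ are distinct elements such that each
$\{e_{i-1},e_i\}$ is a node. These nodes belong alternately to $M'$
and $N'$. We discard all $L$ of them and call the sequence a {\em
window}, with ends $e_0,e_L$ and interior elements
$e_1,\ldots,e_{L-1}$. Put $\varphi_i(u)=u$ for even $i$ and
$\varphi_i(u)=1-u$ for odd $i$. The interior values cease to be
variables, and from now on they are given by
\begin{equation}\label{eqn:window}
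x(e_i)=\Bigl(1-\frac iL\Bigr)\varphi_i(x(e_0))
+\frac iL\,\varphi_i(x(e_L)).
\end{equation}
This agrees with their present values, since $x(e_0)=x(e_L)$ when the
window is created. Both pieces of $M'$ and $N'$ which contain an
interior element are now discarded, so it enters no later window. An
end lies in a discarded piece, so it never becomes an interior
element. We create windows whenever possible.

\medskip
Call an element {\em unsettled} if it is a fractional variable, or an
interior element of a window with a fractional end. Unsettled elements
have values in $(0,1)$. All other elements keep their values for ever
and never become unsettled. A piece of $M$ or $N$ is released as soon
as it contains at most $10L$ unsettled elements.

\medskip
{\bf (ii) The process can continue.} Suppose that no splitting, no new
window and no release is possible, and that there are $m>0$ fractional
variables. Regard each of them as an edge, with one side for $M'$ and
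one for $N'$. A side is attached to the corresponding piece if that
piece is a node, and is {\em free} otherwise. Let $\nu$ be the number
of nodes and $f$ the number of free sides. Summing over the nodes,
\begin{equation}\label{eqn:count}
2(m-\nu)=f+\sum_Q(|Q|-2).
\end{equation}
Joining edges at the nodes of size two, we partition them into paths
and cycles. Each of these has at most $L$ edges, as no new window can
be created. The paths end at free sides or at nodes of size at least
three. Their number is therefore
$\frac12\bigl(f+\sum_{|Q|\ge3}|Q|\bigr)$, which is at most $3(m-\nu)$
by (\ref{eqn:count}). Let $c$ be the number of cycles and put
$d=m-\nu+c$. Then
\[
m\le 3Ld,\qquad f\le 2d .
\]
A window with a fractional end accounts for a free side, and different
windows account for different sides. So there are at most
$m+Lf\le5Ld$ unsettled elements. Consequently $M$ and $N$ together
have fewer than $d$ guarded pieces.

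Consider the changes of the fractional variables which preserve $x(Q)$
for every node $Q$. On each cycle, the equations of the nodes of $M'$
and those of the nodes of $N'$ have the same sum. Hence these changes
form a space of dimension at least $m-(\nu-c)=d$. Since
(\ref{eqn:window}) is linear in the changes, some nonzero direction in
this space also preserves $x(Q)$ for all guarded pieces of $M$ and
$N$. We move in this direction until a variable reaches $0$ or $1$, a
guarded piece can be split, or a guarded piece of $M'$ or $N'$ becomes
tight. A tight guarded piece stays tight as long as it is guarded and
not split, so only finitely many such events occur.

\medskip
We thus reach a state in which all variables are $0$ or $1$, and all
pieces of $M$ and $N$ are released. Let $Q$ be such a piece and
$S\subseteq Q$. After the release, $(1-x)(S)$ grew by at most $10L$.
If $r_Q(S)=0$ it did not grow at all, since then $x=1$ on $S$ at the
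release and $S$ contained no unsettled element. By
(\ref{eqn:decomp}), $1-x$ is now $(\kappa+10L)$-sparse in $M$ and $N$.

\medskip
{\bf (iii) Cutting the windows.} The set $I$ will contain all
variables of value $1$ and no variable of value $0$. For each window
we select a position $j\in\{1,\ldots,L\}$. We give the interior
element $e_i$ the value $\varphi_i(x(e_0))$ if $i<j$, and the value
$\varphi_i(x(e_L))$ if $i\ge j$. Then we reset the value of
$e_{\min\{j,L-1\}}$ to $0$, and put the interior elements of value $1$
into $I$. No two consecutive elements of a window lie in $I$, so $I$
is independent in the discarded pieces. It is independent in the
guarded pieces of $M'$ and $N'$, because there its indicator function
equals $x$. Hence $I\in M'\cap N'$ for every selection.

Let each $j$ be uniformly distributed. Before the reset, the expected
value of $e_i$ is given by (\ref{eqn:window}). Each interior element
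is reset with probability at most $2/L$. So the expectation of
$\mathbf 1_{E\setminus I}$ is at most $1-x+2/L$. By
(\ref{eqn:edmonds}) it is $\kappa_1$-sparse in $M$ and $N$, where
$\kappa_1=\lceil\kappa+10L+2k/L\rceil$.

Now apply Lemma~\ref{lema:round} to $M$ and $N$, with $D=4L$ for both.
Each window is a decision. Its option $j$ carries, in both matroids,
the set of its interior elements not put into $I$, which has fewer
than $L$ elements. Each variable $e$ of value $0$ is a decision with a
single option, which carries $\{e\}$ in both matroids. Condition
(\ref{eqn:half}) holds. We obtain a selection for which
$\mathbf 1_{E\setminus I}$ is $(\kappa_1+4L-2)$-sparse in $M$ and $N$,
and (\ref{eqn:edmonds}) completes the proof.
\end{pf}

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:two}:} Put $t=\lceil k^{3/4}\rceil$,
$L=2\lceil\sqrt k\,\rceil$ and $g=k/t+4$.

We first apply Lemma~\ref{lema:round} to $t$ copies of $M$ and $t$
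copies of $N$, with $D=5$ and $\kappa=\lceil k/t\rceil$ for all of
them. Each element $e$ is a decision with $t$ equally likely options,
and the $i$-th option carries $\{e\}$ in the $i$-th copies only. This
yields a partition $E=E_1\sqcup\ldots\sqcup E_t$ such that
$\chi(M|E_i)\le g$ and $\chi(N|E_i)\le g$ for all $i$. Let
\[
M'=\bigoplus_i M|E_i,\qquad N'=\bigoplus_i N|E_i .
\]
The constant function $x=1/g$ is $1$-sparse in $M'$ and $N'$. The
function $1-x$ is $(k-k/g)$-sparse in $M$ and $N$, and
$k/g\ge t-4t^2/k$. Lemma~\ref{lema:window} gives a set
$I\in M'\cap N'$ such that $\chi(M\setminus I)$ and
$\chi(N\setminus I)$ are at most
\[
k-t+4t^2/k+14L+2k/L\ \le\ k-t+73\sqrt k .
\]
Note that $I$ is the union of the $t$ sets $I\cap E_i\in M\cap N$.

Put $k'=\lfloor k-t+73\sqrt k\rfloor$, and fix $k_0$ such that
$1\le k'\le k-k^{3/4}/2$ for all $k>k_0$. Let
$C=\max\{200,k_0^{1/4}\}$. For $k\le k_0$ the theorem follows from
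Theorem~\ref{thm:BG}. For $k>k_0$ concavity gives
$(k')^{3/4}\le k^{3/4}-\frac38\sqrt k$, so by induction
\[
\chi(M\cap N)\le t+k'+C(k')^{3/4}
\le k+Ck^{3/4}+\Bigl(73-\frac{3C}8\Bigr)\sqrt k
\le k+Ck^{3/4}.
\]
\hfill$\square$

\section{An application}

Let $B_1,\ldots,B_n$ be disjoint bases of a matroid of rank $n$. (If
given bases overlap, we replace the common elements by parallel
copies.) A base is {\em transversal} if it has exactly one element in
each $B_j$. Rota's basis conjecture \cite{HR} predicts that $n$
transversal bases cover $B_1\cup\ldots\cup B_n$. The following
improves the bound $(1+o(1))n$ of \cite{MS}.

\begin{theo}\label{thm:rota}
The set $B_1\cup\ldots\cup B_n$ can be covered by $n+10$ transversal
bases. If $n$ or $n+1$ is a prime, it can be covered by $n+1$
transversal bases.
\end{theo}

\begin{pf}
Let $M$ be the restriction of the matroid to the union of the $B_j$,
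and let $P$ have blocks $B_j$ with all $c_j=1$. Then
$\chi(M)=\chi(P)=n$, so Theorem~\ref{thm:ten} and
Corollary~\ref{cor:between} give covers of the stated sizes by common
independent sets. If such a set misses a block $B_j$, it has fewer
than $n$ elements and can be enlarged by an element of the base $B_j$.
So each of them extends to a transversal base.
\end{pf}

When the blocks are much smaller than the number of bases, no
additional color is needed. Call a set {\em rainbow} if it has at most
one element in each block.

\begin{cor}\label{cor:pairs}
Suppose that the ground set of a matroid is a union of $k$ disjoint
bases and is partitioned into blocks of size at most $b\ge1$. If
$k\ge 2b$, or if $b=2$ and $k\ge3$, then the ground set can be
partitioned into $k$ rainbow bases.
\end{cor}

\begin{pf}
There is a prime $p$ with $b<p\le k$. In the first case this is
Bertrand's postulate, and in the second we take $p=3$.
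Corollary~\ref{cor:between}(i) gives a partition into $k$ rainbow
independent sets. By counting elements, all of them are bases.
\end{pf}

\begin{rem}{\rm
The transversal bases in Theorem~\ref{thm:rota} may overlap, so the
theorem does not prove Rota's conjecture for any new value of $n$. The
constant $10$ comes entirely from the division of $E$ into three
parts, where each part pays for one spare color and for the rounding
error. Reaching $k+1$ for all $k$ by this approach would require
Theorem~\ref{thm:main} for composite numbers of colors. Our proof uses
primality twice, in the congruence for the degree and in the freeness
of the action on tuples of flats.}
\end{rem}

\end{document}
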